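# Isospectral locally symmetric manifolds with different joint spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplace spectrum of a closed locally symmetric manifold of higher rank does not determine the joint spectrum of its invariant differential operators. For every odd prime $n$, Theorem 1.1 gives pairs of closed quotients of $\mathrm{SL}_n(\mathbb R)/\mathrm{SO}(n)$ which are isospectral on functions, on forms of every degree and on all homogeneous bundles, but have different joint spectra. The smallest examples have dimension five.

The proof rests on an exact identity between the trace formulas of certain congruence subgroups of a division algebra, and on a reflection symmetry of the unit lattice of a cyclic field. As a first consequence, the isospectral lattices are not representation equivalent. A second consequence is the order of magnitude of the difference between their joint spectra.

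## §1. Introduction.

On a symmetric space, the Laplacian belongs to a commutative algebra of invariant differential operators, with as many generators as the rank. The joint eigenvalues on a compact quotient are therefore vectors, and the Laplace spectrum records essentially their lengths. For flat tori information is lost in this way, as Milnor's example [Mi] shows. We consider the same problem for irreducible symmetric spaces of noncompact type: must two isospectral closed quotients have the same joint spectrum?

Let $G=\mathrm{SL}_n(\mathbb R)$, let $X=G/\mathrm{SO}(n)$ carry an invariant metric, and let $\mathcal D$ be the algebra of $G$-invariant differential operators on $X$. Let $M=\Gamma\backslash X$, where $\Gamma\subset G$ is a torsion-free cocompact lattice. For a character $\lambda$ of $\mathcal D$ put
$$m_M(\lambda)=\dim\{\phi\in C^\infty(M):\ D\phi=\lambda(D)\phi\ \text{ for all }D\in\mathcal D\}.$$
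The function $m_M$ is the *joint spectrum* of $M$. It is also called the spherical spectrum, since it gives the multiplicities of the spherical representations in $L^2(\Gamma\backslash G)$. It depends only on the isometry class of $M$ (Lemma 4.2).

The answer to the problem is negative.

**Theorem 1.1.** *Let $n$ be an odd prime. There exist torsion-free cocompact lattices $\Gamma_c\subset G$, indexed by $c\in\mathbb Z/n$, such that the manifolds $M_c=\Gamma_c\backslash X$ have the following properties:*

*(i) $M_c$ and $M_{-c}$ are isospectral on functions, on $k$-forms for every $k$, and for the connection Laplacian of the bundle attached to any finite-dimensional unitary representation of $\mathrm{SO}(n)$;*

*(ii) the joint spectra of the $n$ manifolds $M_c$ are pairwise distinct.*

*Such families occur in infinitely many commensurability classes.*

No such example exists in rank one, where $\mathcal D$ is generated by the Laplacian. We make no claim about symmetric spaces other than those in the statement.

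The problem arises from the converse to Sunada's criterion. Two lattices are *representation equivalent* if the unitary representations on their $L^2$-spaces are isomorphic. Their quotients then have the same joint spectrum. The constructions of Vignéras [V] and Sunada [Su], and their higher rank developments [Sp], [L-S-V], [Ra1], [Mc], yield representation equivalent lattices.

The converse has been studied by Pesce [Pe] and Rajan [Ra2, §4.1]; see also [B-P-R, §2] and [B-M-S]. In rank one, isospectrality determines the spherical part of the representation [Pe]. Bartel and Page [B-P] showed that it need not determine the rest: they found hyperbolic $3$-orbifolds which are isospectral on all forms but not representation equivalent. Having rank one, these pairs have equal joint spectra. To our knowledge, it was not known for any irreducible space of higher rank whether even the spherical part is determined. Theorem 1.1 gives the following.

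**Corollary 1.2.** *The lattices $\Gamma_1$ and $\Gamma_{-1}$ are not representation equivalent in the full isometry group of $X$, and do not become so in $G$ after applying an automorphism to one of them. There is a self-adjoint elliptic operator in $\mathcal D$, commuting with all isometries of $X$, whose spectra on $M_1$ and $M_{-1}$ differ.*

By a theorem of Bhagwat and Rajan [B-R], two distinct joint spectra differ at infinitely many characters. In our examples the difference can be measured.

**Theorem 1.3.** *Let $c\ne c'$, and let $\Delta\in\mathcal D$ be the Laplacian. As $T\to\infty$,*
$$\sum_{\lambda(\Delta)\le T^2}\bigl|m_{M_c}(\lambda)-m_{M_{c'}}(\lambda)\bigr|\ \asymp\ T^{\,n-1}.$$

For comparison, Weyl's law gives each manifold $\asymp T^{(n-1)(n+2)/2}$ eigenvalues in this range.

Let us explain the mechanism. As in [V], the groups $\Gamma_c$ are congruence subgroups of a division algebra over $\mathbb Q$ which are conjugate at every place. We sort their elements by the field they generate. All fields except one contribute equally to the $n$ trace formulas. The exception is a cyclic field $E$ of degree $n$, and it singles out a set $S_c$ of units of $E$ for each $c$. The Laplace spectrum sees only the lengths of the logarithms of these units, while the joint spectrum sees the logarithms up to permutation of the coordinates. A suitable lattice of units has an isometry which is not a permutation of coordinates, and we arrange that it exchanges $S_c$ and $S_{-c}$.

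The special role of one cyclic field is the phenomenon of endoscopy, due to Labesse and Langlands [L-L] for $\mathrm{SL}_2$ and to Kazhdan [Ka] for $\mathrm{SL}_n$. Rajan [Ra1] connected it with isospectrality, and it is also behind the examples of [B-P]. Those works obtain isospectrality by excluding the relevant endoscopic representations. Here they are present, with unequal multiplicities, and the discrepancies cancel among representations with the same Casimir eigenvalue.

**Example 1.4.** For $n=3$ one can take $E=\mathbb Q(\cos 2\pi/7)$ and a division algebra of degree $3$ ramified at $3$ and $7$. The logarithms of the units form a hexagonal lattice, and the extra isometry is one of its reflections. The groups $\Gamma_c$ are defined by congruences at $3$, at $7$ and at one auxiliary prime $q\equiv1\pmod{182}$. In the notation of §2, we have $p=7$, $r=3$, $\ell=13$, $m=1$ and $u_0=4\cos^2(2\pi/7)$.

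The theorems are proved in §5. In §2 we construct the sets $S_c$. In §3 we define the lattices and establish the trace identity, which is the main step. The facts needed from harmonic analysis on $X$ are collected in §4.

## §2. Units of cyclic fields.

From now on $n$ is an odd prime and $\zeta=e^{2\pi i/n}$. Fix a prime $p\equiv1\pmod n$, and let $E\subset\mathbb R$ be the subfield of degree $n$ of the $p$-th cyclotomic field. It is cyclic, totally and tamely ramified at $p$, and unramified elsewhere.

Let $U$ be the group of units of $E$ of norm $1$. Since $-1$ has norm $-1$, this group is free abelian of rank $n-1$. For a generator $\sigma$ of $\mathrm{Gal}(E/\mathbb Q)$ put
$$\delta(u)=\prod_{0\le i<j<n}(\sigma^iu-\sigma^ju).$$
An $n$-cycle is an even permutation, so $\delta(u)\in\mathbb Q$. It is nonzero for $u\in U\setminus\{1\}$, and up to sign it does not depend on $\sigma$.

Fix one element of $U\setminus\{1\}$. Choose a prime $r$ which does not divide its value of $\delta$ and which is a primitive root modulo $p$. There are infinitely many such primes, and they are inert in $E$. We take $\sigma$ to be the Frobenius automorphism at $r$.

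We first define a homomorphism on $U$ at each of the primes $p$ and $r$.

Let $\pi$ be a uniformizer of $E_p$, and let $\mu_n\subset\mathbb Z_p^\times$ be the group of $n$-th roots of unity. Every $u\in U$ satisfies $u^n\equiv N(u)=1\pmod\pi$. Hence there is a largest integer $m\ge1$ such that $U\subset\mu_n(1+\pi^m\mathcal O_{E_p})$. Define a nonzero homomorphism $x:U\to\mathbb F_p$ by
$$x\bigl(\varepsilon(1+a\pi^m)\bigr)=a\bmod\pi\qquad(\varepsilon\in\mu_n,\ a\in\mathcal O_{E_p}).$$

**Lemma 2.1.** *We have $x(\sigma u)=\alpha\,x(u)$, where $\alpha\in\mathbb F_p^\times$ has order $n$.*

*Proof.* The formula holds with $\alpha=(\sigma\pi/\pi)^m\bmod\pi$, and $\alpha^n=1$. If $\alpha=1$, then $0=x(N(u))=n\,x(u)$ for all $u$. This is impossible, as $x\ne0$ and $p\ne n$. ∎

Let $\overline U$ be the image of $U$ in $(\mathcal O_E/r)^\times=\mathbb F_{r^n}^\times$.

**Lemma 2.2.** *The order of $\overline U$ has an odd prime divisor $\ell\ne p$ such that $\beta:=r\bmod\ell$ has order $n$.*

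*Proof.* The order of $\overline U$ divides $1+r+\dots+r^{n-1}$. This integer is not divisible by $n^2$, and the only prime it can share with $r-1$ is $n$. So if every prime divisor of $|\overline U|$ divided $r-1$, we would have $\overline U\subset\mathbb F_r^\times$, contrary to the choice of $r$.

Hence some prime divisor $\ell$ of $|\overline U|$ divides $r^n-1$ but not $r-1$. It is odd, since $\ell\equiv1\pmod n$. It differs from $p$, since $r$ has order $p-1>n$ modulo $p$. ∎

Fix a surjection $z:\overline U\to\mathbb F_\ell$, and view it also as a homomorphism on $U$. Then $z(\sigma u)=\beta\,z(u)$.

Let $\mathfrak a\subset\mathbb R^n$ be the hyperplane of vectors with sum zero, with its Euclidean norm. The map $\log u=(\log|\sigma^iu|)_{0\le i<n}$ embeds $U$ as a lattice in $\mathfrak a$.

**Lemma 2.3.** *There is a $\sigma$-stable subgroup $U_0\subset U$ of totally positive units, of finite index $N$ prime to $p\ell$, with the following properties:*

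*(a) $U_0$ has an involutive automorphism $u\mapsto u^*$ such that $(\sigma u)^*=\sigma^{-1}(u^*)$ and $\|\log u^*\|=\|\log u\|$;*

*(b) there is a homomorphism $\eta:U\to\mathbb Z/N$ such that $U_0=\{u:\ \eta(\sigma^iu)=0\text{ for all }i\}$.*

*Proof.* Letting $\zeta$ act as $\sigma$ makes $U$ an invertible module over the Dedekind ring $\mathbb Z[\zeta]$. So $U/U^{p\ell}$ is a cyclic module. Let $u_0$ be the square of a unit representing a generator. As $p\ell$ is odd, $u_0$ also represents a generator. The submodule $U_0$ generated by $u_0$ therefore has finite index prime to $p\ell$, and it consists of totally positive units.

For $a\in\mathbb Z[\zeta]$ put $(u_0^a)^*=u_0^{\bar a}$. This map sends $\sigma^iu_0$ to $\sigma^{-i}u_0$. Since $\sigma$ acts orthogonally on $\mathfrak a$, the scalar product of $\log\sigma^iu_0$ and $\log\sigma^ju_0$ depends only on $\pm(i-j)$. This proves (a).

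The module $U/U_0$ is isomorphic to a finite quotient of $\mathbb Z[\zeta]$, so its character group is again a cyclic module. Any generator $\eta$ satisfies (b). ∎

Put $x^*(u)=x(u^*)$ and $z^*(u)=z(u^*)$ for $u\in U_0$. As $N$ is prime to $p\ell$, the maps $x,z$ are nonzero on $U_0$, and $x^*,z^*$ extend uniquely to homomorphisms on $U$. They satisfy
$$x^*(\sigma u)=\alpha^{-1}x^*(u),\qquad z^*(\sigma u)=\beta^{-1}z^*(u).$$

**Definition 2.4.** For $c\in\mathbb Z/n$, let $S_c$ be the set of $u\in U_0$ for which there exist $s,t\in\mathbb Z/n$ with
$$x^*(u)=\alpha^sx(u)\ne0,\qquad z^*(u)=\beta^tz(u)\ne0,\qquad s-t=c.$$

**Proposition 2.5.** *The sets $S_c$ are nonempty, pairwise disjoint and $\sigma$-stable. Each is a union of cosets of $U_0^{p\ell}$. The map $u\mapsto u^*$ carries $S_c$ onto $S_{-c}$.*

*Proof.* The pair $(s,t)$ is determined by $u$, and depends only on its class modulo $U_0^{p\ell}$. It becomes $(s-2,t-2)$ for $\sigma u$, and $(-s,-t)$ for $u^*$. This gives every assertion except the first.

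The linear forms $x,x^*$ on $U_0/U_0^p$ are eigenvectors of $\sigma$ with distinct eigenvalues, so they are independent. The same holds for $z,z^*$ modulo $\ell$. Since $p\ne\ell$, the map $(x,x^*,z,z^*):U_0\to\mathbb F_p^2\times\mathbb F_\ell^2$ is onto. Hence no $S_c$ is empty. ∎

To use $x^*$, $z^*$ and $\eta$ in a congruence condition, we must read them modulo a prime. The argument for this is a classical one, going back to Chevalley [Ch].

**Lemma 2.6.** *There exist a prime $q\ne p,r$ which splits completely in $E$, a prime $\mathfrak q$ of $E$ above it, and a homomorphism*
$$e=(e_1,e_2,e_3):\mathbb F_q^\times\to\mathbb F_p\times\mathbb F_\ell\times\mathbb Z/N$$
*such that $e(u\bmod\mathfrak q)=(x^*(u),z^*(u),\eta(u))$ for all $u\in U$.*

*Proof.* The target is cyclic of order $h=p\ell N$, and we identify it with $\mu_h$. The field $F=E(\mu_h)$ is abelian over $\mathbb Q$. We claim that the Kummer embedding
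$$\mathrm{Gal}\bigl(F(U^{1/h})/F\bigr)\to\mathrm{Hom}(U,\mu_h)$$
is onto. Otherwise, by duality, there are a prime $s\mid h$ and a unit $u\in U\setminus U^s$ whose $s$-th roots lie in $F$.

If $s$ is odd, the real $s$-th root of $u$ generates a real Galois extension of $E$. It therefore has no other conjugate over $E$. So it lies in $E$, and hence in $U$, a contradiction.

If $s=2$, the field $E(\sqrt u)$ is abelian over $\mathbb Q$ of degree $n$ or $2n$. Hence $u=dw^2$ with $d\in\mathbb Q^\times$ and $w\in E$. Taking norms shows that $d$ is a square. Thus $u$ has square roots in $E$, and one of them has norm $1$, again a contradiction.

By Chebotarev's theorem, infinitely many primes of $F$ of degree one over $\mathbb Q$ have Frobenius element $(x^*,z^*,\eta)$. Take one lying over a prime $q\nmid hr$. Let $\mathfrak q$ be its restriction to $E$, and let $e$ be its $h$-th power residue symbol. ∎

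## §3. A trace identity for division algebras.

Let $B=\bigoplus_{0\le i<n}EJ^i$ be the cyclic algebra with relations
$$JaJ^{-1}=\sigma a\quad(a\in E),\qquad J^n=r.$$
Write $\mathrm{Nrd}$ for its reduced norm and $B^1$ for the group of elements of reduced norm $1$. We have $\mathrm{Nrd}(J)=r$.

Let $\mathbb A$ be the ring of adeles of $\mathbb Q$. Let $\kappa=\prod\kappa_v$ be the character of $\mathbb A^\times/\mathbb Q^\times$ of order $n$ attached to $E$, normalized by $\kappa_r(r)=\zeta$. It is ramified only at $p$, and the product formula gives $\kappa_p(r)=\zeta^{-1}$. Thus $r$ is a local norm from $E$ exactly at the places other than $p$ and $r$. So $B_p$ and $B_r$ are division algebras, and $B$ splits at all other places. (See [Re] for the facts we use about simple algebras.)

We identify $B_\infty^1$ with $G$ in such a way that $u\in U$ becomes $\mathrm{diag}(\sigma^iu)$. We next choose a compact open subgroup $K_v\subset B_v^1$ for each prime $v$.

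*The primes $v\ne p,r$.* Choose a unit $w$ of $\mathcal O_{E,v}=\mathcal O_E\otimes\mathbb Z_v$ of norm $r$. Sending $J$ to $w\sigma$ identifies $\mathcal O_v=\bigoplus\mathcal O_{E,v}J^i$ with $\mathrm{End}_{\mathbb Z_v}(\mathcal O_{E,v})$. If $v$ splits in $E$, the basis of idempotents identifies $\mathcal O_v$ with $\mathrm M_n(\mathbb Z_v)$ and $E_v$ with the diagonal matrices.

For $v\ne q$ put $K_v=B_v^1\cap\mathcal O_v$. Let $K_q$ consist of the matrices in $\mathrm{SL}_n(\mathbb Z_q)$ which are upper triangular modulo $q$. The diagonal entries give homomorphisms $d_0,\dots,d_{n-1}:K_q\to\mathbb F_q^\times$. We order the basis so that $d_i(u)=\sigma^iu\bmod\mathfrak q$ for $u\in U$.

*The prime $r$.* The maximal order $\mathcal O_r$ of $B_r$ has uniformizer $J$ and residue field $\mathcal O_E/r$. Let $K_r$ consist of the elements of $B_r^1$ whose residue lies in $\overline U$. It is normal in $B_r^\times$, and $z$ extends to $K_r$ through the residue map. Conjugation by $\mathcal O_r^\times$ preserves $z$, while $z(JgJ^{-1})=\beta z(g)$.

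*The prime $p$.* The maximal order $\mathcal O_p$ of $B_p$ has uniformizer $\pi$ and residue field $\mathbb F_{p^n}$. Put $K_p=B_p^1\cap\mu_n(1+\pi^m\mathcal O_p)$, a normal subgroup of $B_p^\times$. The formula defining $x$, now with $a\in\mathcal O_p$, extends it to a homomorphism $x:K_p\to\mathbb F_{p^n}$.

For $c\in\mathbb Z/n$, let $H_c$ be the open subgroup of $\prod_vK_v$ defined by
$$x(g_p)=e_1(d_0(g_q)),\qquad z(g_r)=\beta^c\,e_2(d_0(g_q)),\qquad e_3(d_i(g_q))=0\quad\text{for all }i.\tag{3.1}$$
Put $\Gamma_c=B^1\cap H_c$. Since $B$ is a division algebra, $\Gamma_c$ is a cocompact lattice in $G$ [P-R, Ch. 4]. Every element of $B^1$ other than $1$ generates a field of odd degree $n$, and so cannot be a root of unity. Hence $\Gamma_c$ is torsion-free.

Let $R_c$ be the regular representation of $G$ on $L^2(\Gamma_c\backslash G)$, and let $\mathbb T\subset G$ be the diagonal subgroup. For $f\in C_c^\infty(G)$ and regular $t\in\mathbb T$ put
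$$F_f(t)=\prod_{i<j}|t_i-t_j|\int_{\mathbb T\backslash G}f(g^{-1}tg)\,dg.$$
This extends to a smooth compactly supported function on $\mathbb T$, invariant under the group $W$ of permutations of the entries [Kn, Ch. X]. The aim of this section is the following identity.

**Theorem 3.1.** *There is a constant $C>0$ such that, for every $f\in C_c^\infty(G)$, the number*
$$\operatorname{tr}R_c(f)-C\sum_{u\in S_c}F_f(u)$$
*does not depend on $c$.*

We begin with the local computations. For $u\in U\setminus\{1\}$, $j\not\equiv0\pmod n$ and a test function $\varphi$ on $B_v^1$, put
$$O_v(\varphi)=\int_{E_v^\times\backslash B_v^\times}\varphi(g^{-1}ug)\,\kappa_v(\mathrm{Nrd}\,g)^j\,dg.$$
For primes $v\ne p,r$ we give $\mathcal O_v^\times$ and $\mathcal O_{E,v}^\times$ measure $1$. Functions on $K_v$ are extended by zero. The constants $C_v$ below are positive, and do not depend on $u$, on $j$ or on the function.

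**Lemma 3.2.** *If $v\ne q$ splits in $E$, then $O_v(1_{K_v})=|\delta(u)|_v^{-1}$. For every function $\psi$ on $(\mathbb F_q^\times)^n$,*
$$O_q\bigl(\psi(d_0,\dots,d_{n-1})\bigr)=C_q\,|\delta(u)|_q^{-1}\sum_{w\in W}\psi\bigl(d_{w(0)}(u),\dots,d_{w(n-1)}(u)\bigr).$$

*Proof.* Here $\kappa_v$ is trivial. Let $\mathcal N$ be the upper unitriangular group. The substitution $y\mapsto u^{-1}y^{-1}uy$ on $\mathcal N(\mathbb Q_v)$ has Jacobian $|\delta(u)|_v$. So for $\varphi$ supported in $\mathrm{SL}_n(\mathbb Z_v)$, the Iwasawa decomposition gives
$$O_v(\varphi)=|\delta(u)|_v^{-1}\int_{\mathcal N(\mathbb Z_v)}\int_{\mathrm{GL}_n(\mathbb Z_v)}\varphi(k^{-1}uyk)\,dk\,dy.$$
This proves the first formula.

For the second, reduce modulo $q$. The integral over $k$ becomes an average over the complete flags of $\mathbb F_q^n$. The Bruhat cell of a permutation $w$ of length $l(w)$ contains $q^{l(w)}$ flags. Each of them is fixed by $uy$ for a proportion $q^{-l(w)}$ of the elements $y\in\mathcal N(\mathbb F_q)$. When it is fixed, the diagonal entries of $k^{-1}uyk$ are those of $u$, permuted by $w$. Summing over $w$ gives the formula. ∎

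The next statement is a case of Kazhdan's fundamental lemma [Ka]; for $n=3$ see also [Ko]. In prime degree it has a short proof, valid in every residue characteristic, which we include.

**Lemma 3.3.** *If $v\ne r$ is inert in $E$, then $O_v(1_{K_v})=|\delta(u)|_v^{-1}$.*

*Proof.* The number $\omega=\kappa_v(v)^j$ is a primitive $n$-th root of unity. Give a $\mathbb Z_v$-lattice $L=g\mathcal O_{E,v}$ in $E_v$ the weight $\omega^{\operatorname{ord}_v\det g}$. Then $L$ and $vL$ have the same weight. Since $E_v^\times=v^{\mathbb Z}\times\mathcal O_{E,v}^\times$, our integral is the total weight of the $u$-stable lattices modulo $v^{\mathbb Z}$. These are finite in number, because $\mathbb Z_v[u]$ is an order in the field $E_v$.

Write $u=u'+v^aY$ with $u'\in\mathbb Z_v$, $Y\in\mathcal O_{E,v}$ and $a\ge0$ maximal. As $n$ is prime, the residue of $Y$ generates the residue field. Therefore $\mathbb Z_v[Y]=\mathcal O_{E,v}$ and $|\delta(u)|_v^{-1}=v^{an(n-1)/2}$.

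Let $\Sigma(a)$ be the total weight of the $v^aY$-stable lattices modulo $v^{\mathbb Z}$. We have $\Sigma(0)=1$, so it suffices to show that
$$\Sigma(a)=v^{n(n-1)/2}\,\Sigma(a-1)\qquad(a\ge1).\tag{3.2}$$

Let $\mathbf n=(n_0,\dots,n_k)$ be a sequence of positive integers with sum $n$. Consider the chains of $v^aY$-stable lattices
$$L_0\supset L_1\supset\dots\supset L_{k+1}=vL_0,\qquad\dim_{\mathbb F_v}L_i/L_{i+1}=n_i,$$
taken modulo $v^{\mathbb Z}$. Let $\Sigma_{\mathbf n}$ be the sum over these chains of the weight of $L_0$.

For a stable lattice $L$, the element $1+v^aY$ induces a unipotent automorphism $g_L$ of $L/vL$. The number of chains with $L_0=L$ is $\chi_{\mathbf n}(g_L)$, where $\chi_{\mathbf n}$ is the permutation character of $\mathrm{GL}_n(\mathbb F_v)$ on flags of type $\mathbf n$. This character does not depend on the order of the $n_i$ [D-M]. Hence $\Sigma_{\mathbf n'}=\Sigma_{\mathbf n}$ for $\mathbf n'=(n_1,\dots,n_k,n_0)$.

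On the other hand, replacing a chain by $L_1\supset\dots\supset L_{k+1}\supset vL_1$ shows that $\Sigma_{\mathbf n'}=\omega^{n_0}\Sigma_{\mathbf n}$. If $k\ge1$, then $\omega^{n_0}\ne1$, and so $\Sigma_{\mathbf n}=0$. It follows that
$$\Sigma(a)=\Sigma_{(n)}=\sum_{\mathbf n}(-1)^k\,\Sigma_{\mathbf n}.$$

Since $n$ is odd, $\sum_{\mathbf n}(-1)^k\chi_{\mathbf n}$ is the Steinberg character. It takes the value $v^{n(n-1)/2}$ at the identity and vanishes at all other unipotent elements [D-M]. Finally, $g_L=1$ exactly when $L$ is stable under $v^{a-1}Y$. This proves (3.2). ∎

**Lemma 3.4.** *Let $\psi$ be a function on $\mathbb F_\ell$, and let $\psi'$ be a function on $\mathbb F_{p^n}$ supported in $\mathbb F_p$. Then*
$$O_r(\psi\circ z)=C_r\sum_{b\in\mathbb Z/n}\zeta^{-jb}\,\psi(\beta^bz(u)),\qquad O_p(\psi'\circ x)=C_p\sum_{a\in\mathbb Z/n}\zeta^{ja}\,\psi'(\alpha^ax(u)).$$

*Proof.* The space $E_r^\times\backslash B_r^\times$ is the disjoint union of the images of the $n$ sets $J^{-b}\mathcal O_r^\times$, and these have equal measure. On the $b$-th one we have $z(g^{-1}ug)=\beta^bz(u)$ and $\kappa_r(\mathrm{Nrd}\,g)=\zeta^{-b}$. This gives the first formula.

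At $p$ we have $B_p^\times=E_p^\times\mathcal O_p^\times$, so we may integrate over $g\in\mathcal O_p^\times$. Conjugation by $\pi^m$ induces an automorphism $\varrho$ of $\mathbb F_{p^n}$. Lemma 2.1 shows that $n\nmid m$, so $\varrho$ generates the Galois group over $\mathbb F_p$. Writing $\bar g$ for the residue of $g$, we have
$$x(g^{-1}ug)=x(u)\,\varrho(\bar g)/\bar g.$$
Since $\kappa_p$ is tame, $\kappa_p(\mathrm{Nrd}\,g)$ is a nontrivial character of the class of $\bar g$ in $\mathbb F_{p^n}^\times/\mathbb F_p^\times$. The integral is thus a fixed positive multiple of a sum over this finite group. If $x(u)=0$, both sides of the formula vanish.

Suppose $x(u)\ne0$. By Hilbert's Theorem 90, $\bar g\mapsto\varrho(\bar g)/\bar g$ identifies $\mathbb F_{p^n}^\times/\mathbb F_p^\times$ with the group of elements of norm $1$. This group meets $\mathbb F_p$ in exactly $n$ elements, so only $n$ classes can contribute. They are the classes of the elements $g=J^{-a}$, since these give $x(g^{-1}ug)=x(\sigma^au)=\alpha^ax(u)$. For them $\kappa_p(\mathrm{Nrd}\,g)=\kappa_p(r)^{-a}=\zeta^a$, which proves the second formula. ∎

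*Proof of Theorem 3.1.* Put $\Phi=f\otimes1_{H_0}$. For $g\in B_{\mathbb A}^\times$ define
$$k(g)=\sum_{\gamma\in B^1}\Phi(g^{-1}\gamma g),\qquad\Theta(g)=\int_{B^1\backslash B^1_{\mathbb A}}k(sg)\,ds.$$
Both are continuous functions on the compact space $Z=\mathbb A^\times B^\times\backslash B_{\mathbb A}^\times$. On $Z$ and on $B^1\backslash B^1_{\mathbb A}$ we use the invariant probability measures.

Let $b_c\in B_{\mathbb A}^\times$ have component $J^c$ at $r$ and $1$ elsewhere. It normalizes $\prod K_v$, and
$$b_cH_0b_c^{-1}=H_c,\qquad\kappa(\mathrm{Nrd}\,b_c)=\zeta^c.$$
Strong approximation [P-R, Thm. 7.12] gives $B^1\backslash B^1_{\mathbb A}/H_c=\Gamma_c\backslash G$. The $H_c$ all have the same index in $\prod K_v$, so the volume $V$ of $\Gamma_c\backslash G$ does not depend on $c$. Integrating the kernel of $R_c(f)$ over the diagonal, we get
$$\operatorname{tr}R_c(f)=V\,\Theta(b_c).\tag{3.3}$$

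We claim that $\Theta(g)$ depends only on $\kappa(\mathrm{Nrd}\,g)$. It is invariant under $B^1_{\mathbb A}$, so it is a function of $\mathrm{Nrd}\,g$. It is invariant under $\mathbb A^\times$ and under $B^\times$, and $\mathrm{Nrd}(B^\times)=\mathbb Q^\times$ by the Hasse–Schilling–Maass theorem. It is also right invariant under every finite adele normalizing $H_0$. These include $\prod_{v\ne p,q}\mathcal O_v^\times$ and the diagonal units at $q$. So, as a function of $\mathrm{Nrd}\,g$, it is invariant under
$$\mathbb Q^\times\cdot\Bigl(\mathbb R^\times\times(\mathbb Z_p^\times)^n\times\prod_{v\ne p}\mathbb Z_v^\times\Bigr),$$
where $(\mathbb Z_p^\times)^n$ denotes the $n$-th powers. This group is the kernel of $\kappa$, which proves the claim.

By uniqueness of the invariant measure on $Z$, averaging over $B^1\backslash B^1_{\mathbb A}$ does not change integrals over $Z$. Fourier inversion on $\mathbb Z/n$ therefore gives
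$$\Theta(b_c)=\sum_{j\in\mathbb Z/n}\zeta^{-jc}I_j,\qquad I_j=\int_Zk(g)\,\kappa(\mathrm{Nrd}\,g)^j\,dg.\tag{3.4}$$

Let $j\ne0$. We unfold $I_j$ according to the $B^\times$-conjugacy classes in $B^1$; by compactness only finitely many contribute. The class of $1$ contributes $0$. Any other $\gamma$ has as centralizer the multiplicative group of the field $F=\mathbb Q(\gamma)$, of degree $n$. Its contribution has the factor
$$\int_{\mathbb A^\times F^\times\backslash\mathbb A_F^\times}\kappa(N_{F/\mathbb Q}\,t)^j\,dt.$$
By class field theory this vanishes unless $F\cong E$. In that case, by the Skolem–Noether theorem, $\gamma$ is conjugate to exactly $n$ elements $u$ of $E$. For a nonzero contribution, $u$ must be conjugate into $K_v$ for every $v$, and so $u\in U$. We obtain
$$I_j=C'\sum_{u\in U\setminus\{1\}}\ \int_{\mathbb A_E^\times\backslash B_{\mathbb A}^\times}\Phi(g^{-1}ug)\,\kappa(\mathrm{Nrd}\,g)^j\,dg,$$
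with $C'>0$ independent of $f$ and $j$.

Split $H_0$ according to the common values of the two sides of the first two equations in (3.1). This writes $1_{H_0}$ as a sum of $p\ell$ products of local functions, to which Lemmas 3.2–3.4 apply. The integral at infinity is $|\delta(u)|_\infty^{-1}F_f(u)$. At $q$, Lemmas 2.6 and 2.3(b) show that the last condition of (3.1) amounts to $u\in U_0$. Also, each index $i$ occurs as $w(0)$ for $(n-1)!$ permutations $w$.

By the product formula for $\delta(u)\in\mathbb Q^\times$, the adelic integral is therefore zero for $u\notin U_0$. For $u\in U_0$ it is a fixed positive multiple of
$$F_f(u)\,|\delta(u)|_p\,|\delta(u)|_r\sum_{a,b,i}\zeta^{j(a-b)},\tag{3.5}$$
where the sum runs over the triples $(a,b,i)\in(\mathbb Z/n)^3$ such that
$$\alpha^ax(u)=\alpha^{-i}x^*(u),\qquad\beta^bz(u)=\beta^{-i}z^*(u).$$

If $x(u)=0$, the conditions do not involve $a$, and the sum vanishes. Likewise it vanishes if $z(u)=0$. In the remaining case the sum is empty unless $u$ lies in some $S_{c'}$. If it does, and $s,t$ are as in Definition 2.4, the solutions are $a=s-i$, $b=t-i$ with $i$ arbitrary. The sum is then $n\zeta^{jc'}$.

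For $u\in S_{c'}$ the values $z(\sigma^iu)$ are distinct. So the conjugates of $u$ are distinct modulo $r$, and $|\delta(u)|_r=1$. The values $x(\sigma^iu)$ are also distinct. So each difference of two conjugates has the valuation of $\pi^m$, and $|\delta(u)|_p=p^{-m(n-1)/2}$. Both absolute values in (3.5) are thus constant, and
$$I_j=C''\sum_{c'}\zeta^{jc'}\sum_{u\in S_{c'}}F_f(u)\qquad(j\ne0),$$
with $C''>0$ independent of $f$ and $j$. Substituting in (3.4) gives
$$\Theta(b_c)=I_0-C''\sum_{c'}\sum_{u\in S_{c'}}F_f(u)+nC''\sum_{u\in S_c}F_f(u).$$
Only the last term depends on $c$. By (3.3), the theorem holds with $C=nVC''$. ∎

## §4. Auxiliary results on the symmetric space.

We recall some standard facts from [Kn] and [He, Ch. IV], with compatible normalizations of the measures and of the metric. The group $\mathbb T$ is the product of a finite group of signs and $A=\exp\mathfrak a$. A character $\epsilon$ of the signs and a real linear form $\nu\in\mathfrak a^*$ define a unitary character $\epsilon\otimes e^{i\nu}$ of $\mathbb T$. The associated principal series representation satisfies
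$$\operatorname{tr}\pi_{\epsilon,\nu}(f)=\int_{\mathbb T}F_f(t)\,(\epsilon\otimes e^{i\nu})(t)\,dt.\tag{4.1}$$
Its restriction to $\mathrm{SO}(n)$ does not depend on $\nu$. The Casimir operator acts on it by $-\|\nu\|^2$ plus a constant independent of $\epsilon$ and $\nu$.

Let $\mathcal H$ be the convolution algebra of $\mathrm{SO}(n)$-bi-invariant functions in $C_c^\infty(G)$. By the spherical Paley–Wiener theorem of Gangolli and Helgason [He, Ch. IV, §7],
$$f\mapsto F_f|_A\quad\text{maps }\mathcal H\text{ onto }C_c^\infty(A)^W.\tag{4.2}$$

Let $\Omega$ be the spherical unitary dual of $G$, viewed as a locally compact set of characters of $\mathcal D$. Each $f\in\mathcal H$ has a spherical transform $\hat f\in C_0(\Omega)$. For $M=\Gamma\backslash X$ we have the absolutely convergent expansion
$$\operatorname{tr}R_\Gamma(f)=\sum_{\lambda\in\Omega}m_M(\lambda)\hat f(\lambda).\tag{4.3}$$
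Each $\nu\in\mathfrak a^*$ defines a point $\lambda_\nu\in\Omega$, and $\lambda_\nu=\lambda_{\nu'}$ exactly when $\nu'\in W\nu$. The function $\nu\mapsto\hat f(\lambda_\nu)$ is the Fourier transform of $F_f|_A$.

**Lemma 4.1.** *Let $a$ be a function on $\Omega$. If $\sum a(\lambda)\hat f(\lambda)$ converges absolutely to $0$ for every $f\in\mathcal H$, then $a=0$.*

*Proof.* The transforms $\hat f$ form a subalgebra of $C_0(\Omega)$ which is closed under conjugation, separates points and has no common zero. It is dense, by the Stone–Weierstrass theorem. For each $f_0\in\mathcal H$, the finite measure with point masses $a(\lambda)\hat f_0(\lambda)$ annihilates this subalgebra, and hence is zero. As $f_0$ is arbitrary, $a=0$. ∎

Let $\theta(g)={}^tg^{-1}$. Since $n$ is odd, both the isometry group of $X$ and the automorphism group of $G$ are $G\rtimes\langle\theta\rangle$.

**Lemma 4.2.** *The lattices $\Gamma$ and $\theta\Gamma$ have the same joint spectrum. Equivalently, $m_M(\theta\lambda)=m_M(\lambda)$ for all $\lambda$.*

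*Proof.* For $f\in\mathcal H$, the Cartan decomposition gives $f(\theta g)=f(g^{-1})$. The trace $\int_{\Gamma\backslash G}\sum_\gamma f(g^{-1}\gamma g)\,dg$ is unchanged when $\gamma$ is replaced by $\gamma^{-1}$. Hence $\operatorname{tr}R_{\theta\Gamma}(f)=\operatorname{tr}R_\Gamma(f)$, and we apply (4.3) and Lemma 4.1. ∎

Let $\tau$ be an irreducible unitary representation of $\mathrm{SO}(n)$, and let $\Delta_\tau$ be the connection Laplacian of the associated bundle.

**Lemma 4.3.** *Let $h$ be the Fourier transform of an even function in $C_c^\infty(\mathbb R)$. There exists $f\in C_c^\infty(G)$ such that:*

*(a) for every closed quotient $M=\Gamma\backslash X$, the trace of $h(\sqrt{\Delta_\tau})$ on $M$ is $\operatorname{tr}R_\Gamma(f)$;*

*(b) for $a\in A$, the value $F_f(a)$ depends only on $\|\log a\|$.*

*Proof.* By ellipticity and finite propagation speed, $h(\sqrt{\Delta_\tau})$ is given on $X$ by convolution with a smooth compactly supported function $G\to\mathrm{End}(\tau)$. Let $f$ be its pointwise trace. The kernel on $M$ is obtained by summing over $\Gamma$, which gives (a).

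In the same way, $\operatorname{tr}\pi_{\epsilon,\nu}(f)$ is the trace of $h(\sqrt{\Delta_\tau})$ on the space of $\mathrm{SO}(n)$-invariants in $\pi_{\epsilon,\nu}\otimes\tau$. The dimension $d_\epsilon$ of this space does not depend on $\nu$. The operator $\Delta_\tau$ differs from the negative of the Casimir operator by a constant. Hence
$$\operatorname{tr}\pi_{\epsilon,\nu}(f)=d_\epsilon\,h\Bigl(\sqrt{\|\nu\|^2+c_\tau}\Bigr)$$
for some constant $c_\tau$. Summing (4.1) over $\epsilon$, we see that the Fourier transform of $F_f|_A$ is radial. So $F_f|_A$ is radial. ∎

## §5. Proof of the main theorems.

Let $\Gamma_c$ be the lattices defined by (3.1). Theorem 3.1 states that
$$\operatorname{tr}R_c(f)-\operatorname{tr}R_{c'}(f)=C\Bigl(\sum_{u\in S_c}F_f(u)-\sum_{u\in S_{c'}}F_f(u)\Bigr).\tag{5.1}$$
All the units occurring here are totally positive, so they lie in $A$.

*Proof of Theorem 1.1.* Let $\tau$, $h$ and $f$ be as in Lemma 4.3. The bijection $u\mapsto u^*$ from $S_c$ to $S_{-c}$ preserves $\|\log u\|$, and hence preserves $F_f(u)$. So the right side of (5.1) vanishes for $c'=-c$, and $h(\sqrt{\Delta_\tau})$ has the same trace on $M_c$ and on $M_{-c}$.

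The functions $h$ are dense among the even Schwartz functions, and the eigenvalue counting functions grow polynomially. Therefore $\Delta_\tau$ has the same spectrum on the two manifolds. A general representation of $\mathrm{SO}(n)$ is a sum of irreducible ones. By Kuga's lemma, the Hodge Laplacian is the negative of the Casimir operator, so on each irreducible summand of the bundle of $k$-forms it differs from $\Delta_\tau$ by a constant. This proves (i).

Now let $c\ne c'$, and choose $u\in S_c$. If $u'\in U_0$ and $\log u'$ is a permutation of $\log u$, then $u'$ is a Galois conjugate of $u$, and so $u'\in S_c$. Hence the finite set $W\log u$ does not meet the discrete closed set $W\log S_{c'}$.

By (4.2), there is $f\in\mathcal H$ such that $F_f$ is nonnegative on $A$, positive at $u$ and zero on $S_{c'}$. For this $f$ the right side of (5.1) is positive. By (4.3) the joint spectra of $M_c$ and $M_{c'}$ differ, which proves (ii).

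Finally, every subgroup of finite index in $\Gamma_c$ is Zariski dense in $G$, so it spans $B$ over $\mathbb Q$. The commensurability class of $M_c$ therefore determines $B$ up to isomorphism or anti-isomorphism. In particular it determines the set $\{p,r\}$ of ramified primes. As $r$ can be chosen in infinitely many ways, we obtain infinitely many classes. ∎

*Proof of Corollary 1.2.* By Lemma 4.2, applying an automorphism of $G$ to a lattice does not change its joint spectrum. Moreover, the restriction of $L^2(\Gamma\backslash\mathrm{Isom}(X))$ to $G$ is $L^2(\Gamma\backslash G)\oplus L^2(\theta\Gamma\backslash G)$, whose spherical multiplicities are $2m_M(\lambda)$. The first assertion now follows from Theorem 1.1(ii).

The algebra of $\theta$-invariants in $\mathcal D$ is finitely generated and separates the orbits $\{\lambda,\theta\lambda\}$. Choose formally self-adjoint generators $D_1,\dots,D_k$, and an integer $s$ larger than their orders. For real numbers $t_i$, the operator
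$$P=\Delta^s+\sum t_iD_i$$
is elliptic and self-adjoint, and it commutes with all isometries. Choose $(t_i)$ outside countably many hyperplanes, so that $P$ takes distinct values on the distinct orbits occurring in $M_1$ or $M_{-1}$. By Lemma 4.2, the spectrum of $P$ on each of these manifolds then determines its joint spectrum. So the two spectra of $P$ differ. ∎

*Proof of Theorem 1.3.* By Proposition 2.5, $1_{S_c}-1_{S_{c'}}$ is a periodic function on the lattice $\log U_0\subset\mathfrak a$. Poisson summation turns the right side of (5.1), for $f\in\mathcal H$, into
$$\sum_{\nu\in L}b(\nu)\,\hat f(\lambda_\nu),$$
where $L$ is a lattice in $\mathfrak a^*$ and $b$ is a periodic function on $L$, independent of $f$. By (4.3) and Lemma 4.1,
$$m_{M_c}(\lambda)-m_{M_{c'}}(\lambda)=\sum_{\nu\in L,\ \lambda_\nu=\lambda}b(\nu).\tag{5.2}$$
Since $\lambda_\nu(\Delta)-\|\nu\|^2$ is constant and $\dim\mathfrak a=n-1$, the upper bound follows.

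For the lower bound, extend $b$ by zero to $\mathfrak a^*$ and put $\tilde b(\nu)=\sum_{w\in W}b(w\nu)$. This is the value of (5.2) at $\lambda_\nu$, multiplied by the order of the stabilizer of $\nu$ in $W$. By Theorem 1.1(ii), $\tilde b$ is not identically zero.

Group the terms of $\tilde b$ according to the commensurability class of the lattice $w^{-1}L$. Each group sums to a periodic function on a lattice, and at least one of these functions is nonzero. Its absolute value is bounded below by a positive constant at $\gg T^{n-1}$ points of norm at most $T$. Two incommensurable lattices meet in a group of rank at most $n-2$, so the other groups affect only $O(T^{n-2})$ of these points. This proves the lower bound. ∎
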